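\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Intervals in the projections of self-conformal sets and Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if a rational map has hyperbolic dimension greater than $1$ then every orthogonal projection of its Julia set contains an interval, and so does every pinned distance set. We deduce this from a theorem on smooth images of planar self-conformal sets of dimension greater than $1$ that satisfy a separation condition on Schwarzian derivatives.
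\end{abstract}

\section{Introduction}

\subsection{Overview}

By Marstrand's theorem \cite{Mar}, a Borel set $K\subseteq\R^2$ with $\dim_H K>1$ has projections of positive length in almost every direction. The theorem does not say which directions are good, and it does not provide an interval. When $K$ is generated by a dynamical system one expects more on both counts: unless there is an algebraic obstruction, every projection should contain an interval. Farkas \cite{Far} discusses the link between positive length and intervals, and proves that a strongly separated self-similar $1$-set projects onto an interval in only finitely many directions. Here we work above the critical dimension $1$.

The dimension of a prescribed projection is well understood, by the work of Hochman and Shmerkin \cite{HS} and, for self-conformal sets, of Bruce and Jin \cite{BJ}. Shmerkin and Solomyak \cite{SS} obtained positive length for self-similar sets outside a zero-dimensional set of directions. Very recently Algom, Rodriguez Hertz and Wang \cite{ARHW} proved that every projection of a planar self-conformal measure of dimension greater than $1$ is absolutely continuous, provided the system is not conjugate to a self-similar one.

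Much less is known about intervals, and positive measure does not in general force interior even for self-similar sets \cite{CJPPS}. Moreira and Yoccoz \cite{MY} found intervals in the projections of generic products of regular Cantor sets, and Takahashi \cite{Tak} treated planar self-similar sets. Both results require a perturbation of the set.

We find an interval in every projection of a given set, with no perturbation, no thickness assumption and no exceptional direction. The result covers every rational map of hyperbolic dimension greater than $1$. It is of interest when the Julia set is totally disconnected.

\subsection{Definitions and notations}

Let $D\subseteq\C$ be the open unit disc. A \textit{conformal IFS} is a finite family $\{f_a\}_{a\in\I}$ of maps, holomorphic and injective near $\overline D$, with $f_a(\overline D)\subseteq D$ and $|f_a'|<1$ on $\overline D$. Its attractor $K$ is a \textit{self-conformal set}. The \textit{strong separation condition} (SSC) means that the sets $f_a(K)$ are disjoint. We then identify each point of $K$ with its address.

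For a word $w=a_1\dots a_n$ put $f_w=f_{a_1}\circ\dots\circ f_{a_n}$, $K_w=f_w(K)$ and $r_w=|f_w'(0)|$. We write $w\cdot y$ for $f_w(y)$. The notations $\lesssim$, $\approx$ and $O(\cdot)$ hide constants that depend only on the system and on the function being studied, unless a subscript says otherwise. By the Koebe distortion theorem, $|f_w'|\approx r_w$ on $\overline D$ and $r_{vw}\approx r_vr_w$. The \textit{$\rho$-prefix} of a point is its shortest prefix $w$ with $r_w\le\rho$, so $r_w\approx\rho$. Under the SSC, the cylinders of distinct $\rho$-prefixes are $\gtrsim\rho$ apart.

A \textit{past} is a left-infinite sequence $\theta=\dots a_{-2}a_{-1}$. Its \textit{limit geometry}, in the sense of Sullivan \cite{Sul}, is the univalent map
\[
\Phi_\theta=\lim_{n\to\infty}\frac{f_w-f_w(0)}{f_w'(0)},\qquad w=a_{-n}\dots a_{-1}.
\]
The $n$th term is within $O(r_w)$ of the limit on a neighbourhood of $\overline D$. Let $\mathcal Sf=f'''/f'-\frac32(f''/f')^2$ be the Schwarzian derivative and put $S_\theta=\mathcal S\Phi_\theta$. These functions are uniformly bounded near $\overline D$, and
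\begin{equation}\label{eq:S}
S_{\theta w}=\mathcal Sf_w+(f_w')^2\,S_\theta\circ f_w .
\end{equation}

\begin{defn}
A conformal IFS is \textit{Schwarzian separated} if the map $\theta\mapsto S_\theta$ is countable-to-one.
\end{defn}

Related conditions on the line appear in \cite{RS} and \cite{BKT}.

Let $F$ be a rational map of degree at least $2$ with Julia set $J$. Its \textit{hyperbolic dimension} is the supremum of $\dim_HK$ over the conformal IFSs with the SSC that consist, after a M\"obius change of coordinate, of branches of inverse iterates of $F$. Such attractors lie in $J$. This agrees with the usual definition (see \cite{Rem}), and it equals $\dim_HJ$ when $F$ is hyperbolic.

\subsection{Intervals in every direction}

Our main results are the following. They are proved in Section \ref{sec:main} and Section \ref{sec:julia}.

\begin{thm}\label{thm:main}
Let $K$ be the attractor of a Schwarzian separated conformal IFS that satisfies the SSC, and assume that $\dim_HK>1$. Let $\Pi$ be a real $C^\infty$ function on an open set $U$, with non-zero gradient at some point of $K\cap U$. Then $\Pi(K\cap U)$ contains an interval. In particular, every orthogonal projection of $K$ is the closure of its interior.
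\end{thm}

\begin{thm}\label{thm:julia}
Let $F$ be a rational map of hyperbolic dimension greater than $1$, with Julia set $J$. Then every orthogonal projection of $J\cap\C$ contains an interval. For every $z_0\in\C$, the set $\{|z-z_0|:z\in J\cap\C\}$ contains an interval.
\end{thm}

The threshold $1$ cannot be lowered, and Theorem \ref{thm:main} fails without some non-linearity assumption (Example \ref{ex:cubic}).

\begin{rem}
Our hypothesis is stronger than the one in \cite{ARHW}. It excludes systems of M\"obius maps, for which $S_\theta=0$, so we say nothing about limit sets of Kleinian groups. We do not know whether every system that is not conjugate to a M\"obius one satisfies the conclusion of Theorem \ref{thm:main}.
\end{rem}

The proof shows that if a thin tube around a level curve of $\Pi$ carries enough mass, then the mass is spread evenly across the tube. A thinner tube then again carries enough mass, and we iterate. To prove the even spread, we pull the tube back from many cylinders. We find two pulled-back curves whose distance changes by a small definite amount between two points of $K$. A martingale argument turns this change into a translation invariance across the tube.

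The use of a reverse martingale and a shear to produce invariance is modelled on the exponential drift of Benoist and Quint \cite{BQ} and the high entropy method of Einsiedler and Katok \cite{EK}. The selection of typical words in Section \ref{sec:sub} is in the spirit of the local entropy averages of \cite{HS}.

\section{A subsystem of typical words}\label{sec:sub}

In Sections \ref{sec:sub}--\ref{sec:main} we assume the hypotheses of Theorem \ref{thm:main}. Replacing $\Pi$ by some $\Pi\circ f_w$, we may assume that $\Pi$ is smooth and has no critical point near $\overline D$. Let $G_p$ be the gradient of $\Pi\circ f_p$, regarded as a complex number. Then $|G_p|\approx r_p$, the functions $\log G_p$ are uniformly Lipschitz, and
\[
G_{pv}(y)=G_p(v\cdot y)\,\overline{f_v'(y)} .
\]
The \textit{$k$-jet} of a level curve at a point consists of its normal direction, its curvature, and the first $k-2$ derivatives of the curvature with respect to arc length.

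\begin{prop}\label{prop:sub}
There are $s\in(1,2]$ and an integer $k_0\geq2$ with the following property. For every $\eps>0$ there are $M$, $V\subseteq\I^M$ and $r_0>0$ such that the subsystem $\{f_v\}_{v\in V}$ and its uniform Bernoulli measure $\mu$ satisfy (a)--(c). In these statements words, cylinders and implicit constants refer to the subsystem.

(a) $r_w^{s+\eps}\lesssim\mu(K_w)\lesssim r_w^{s-\eps}$ for every word $w$.

(b) If $r_p\le r_0$, $x\in\R$ and $\rho>0$, then
\[
\mu\{z\in K_p:|\Pi(z)-x|\le\rho\}\lesssim(\rho/r_p)^{1-\eps}\mu(K_p).
\]

(c) Let $y\in K$ and $0<\rho<1$. Consider the words $p$ with $r_p\le r_0\rho$ for which the $k_0$-jet at $y$ of the level curve of $\Pi\circ f_p$ through $y$ lies in a given ball of radius $\rho^{2k_0}$. Altogether these words have $\lesssim\rho^{-(s-1)/8}$ suffixes $u$ with $r_u\geq\rho$.
\end{prop}

Fix $1<s_0<\dim_HK$. After passing to an iterate, we can choose a positive probability vector with $p_a\le\min_{\overline D}|f_a'|^{s_0}$. Its Bernoulli measure $\mu_0$ satisfies $\mu_0(B(z,\rho))\lesssim\rho^{s_0}$. Let $h$ be its entropy and $\chi$ its Lyapunov exponent, and put $s=h/\chi\in(1,2]$.

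A \textit{state} is a triple $\omega=(\theta,z,\varphi)$, where $\theta$ is a past, $z\in K$ and $\varphi$ is an angle. The map
\[
T(\theta,a\cdot y,\varphi)=(\theta a,\,y,\,\varphi-\arg f_a'(y))
\]
preserves the product $P$ of the Bernoulli measure on pasts, $\mu_0$ and normalised Lebesgue measure. Put
\[
\ell_\omega(\zeta)=\operatorname{Re}\Big(e^{-i\varphi}\,\frac{\Phi_\theta(\zeta)-\Phi_\theta(z)}{\Phi_\theta'(z)}\Big),
\]
and let $\Gamma_\omega$ be the germ at $z$ of the curve $\{\ell_\omega=0\}$. If $\theta$ ends with the word $p$ and $\varphi=\arg G_p(z)$, then
\begin{equation}\label{eq:state}
\frac{\Pi\circ f_p-\Pi\circ f_p(z)}{|G_p(z)|}=\ell_\omega+O_k(r_p)\qquad\text{in }C^k(\overline D)
\end{equation}
for every $k$. Moreover, if $z=a\cdot y$, then $T\omega$ is related in the same way to $pa$ and $y$. So successive pull-backs of a level curve of $\Pi$ are described by an orbit of $T$.

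\begin{lem}\label{lem:erg}
Let $U$ be an open set of states with $P(U)>1-\eps_1$. Call $v\in\I^M$ good if, for all $\theta$, all $z\in K_v$ and all $\varphi$, we have $T^j(\theta,z,\varphi)\in U$ for all but $2\eps_1M$ of the $j\in[0,M]$. Then the total weight of the good words tends to $1$ as $M\to\infty$.
\end{lem}

\begin{proof}
Suppose that $T$ is not ergodic. Fourier expansion in $\varphi$ and Liv\v sic's theorem \cite[Chapter 4]{PP} give an integer $q\ne0$ and a continuous unimodular function $\psi$ on $K$ such that $(f_a'/|f_a'|)^q=(\psi\circ f_a)/\psi$ on $K$ for every $a$. Iterating, we see that on $K$ the function $(\Phi_\theta'/|\Phi_\theta'|)^q$ is independent of $\theta$, up to a constant factor. So for any two pasts the harmonic function $\arg(\Phi_\theta'/\Phi_{\theta'}')$ takes only countably many values on $K$. Since $\dim_HK>1$, it is constant. Hence all the $\Phi_\theta$ coincide, which contradicts Schwarzian separation. Thus $T$ is ergodic.

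Take a continuous function $0\le g\le1_U$ with $\int g\,\mathrm dP>1-\eps_1$. As $T$ commutes with rotations of $\varphi$, the Birkhoff averages of $g$ are equicontinuous in $\varphi$. So for almost every $(\theta,z)$ they converge to $\int g\,\mathrm dP$ uniformly in $\varphi$. Changing $\theta$, or the letters of $z$ after the $M$th, moves $T^j(\theta,z,\varphi)$ by an amount that tends to $0$ as $\min\{j,M-j\}\to\infty$. The lemma follows.
\end{proof}

\begin{lem}\label{lem:decode}
For every $\eps_1>0$ there are $k_0$, $\rho_1>0$ and an open set $U_1$ with $P(U_1)>1-\eps_1$ such that the following holds. If two states in $U_1$ have the same point $z$ and the $k_0$-jets of their curves are $\rho_1$-close, then their pasts have the same last letter.
\end{lem}

\begin{proof}
Let $g(\theta)$ be the conditional probability, given $S_\theta$, of the last letter of $\theta$. By (\ref{eq:S}) and analytic continuation, the pairs $(S_{\theta a},a)$ and $(S_\theta,a)$ determine each other. Hence the conditional probability of the whole past $\theta$, given $S_\theta$, is the product of the values of $g$ along the shifts of $\theta$. The fibres are countable, so this product is almost surely positive. By recurrence, $g=1$ almost surely. So there is a compact set $\Theta$ of pasts, of measure greater than $1-\eps_1$, on which $S_\theta$ determines the last letter.

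Fix $\theta\in\Theta$ and $z\in K$. Let $\Theta'$ consist of the pasts in $\Theta$ whose last letter differs from that of $\theta$. We claim that for almost every $\varphi$ there is no $\theta'\in\Theta'$ with $\Gamma_{(\theta,z,\varphi)}=\Gamma_{(\theta',z,\varphi)}$. Put $\zeta_0=\Phi_\theta(z)$ and
\[
Q_{\theta'}=\mathcal S(\Phi_{\theta'}\circ\Phi_\theta^{-1})=\frac{S_{\theta'}-S_\theta}{(\Phi_\theta')^2}\circ\Phi_\theta^{-1}.
\]
None of these functions vanishes identically. By compactness, there are $d$ and $c>0$ such that $\max_{j\le d}|Q_{\theta'}^{(j)}(\zeta_0)|\geq c$ for all $\theta'\in\Theta'$.

If the two curves coincide, then $\Phi_{\theta'}\circ\Phi_\theta^{-1}$ maps a segment through $\zeta_0$ into a line. The direction $\psi$ of this segment differs from $\varphi$ by a fixed amount. A real function has a real Schwarzian derivative, so $e^{i(j+2)\psi}Q_{\theta'}^{(j)}(\zeta_0)\in\R$ for every $j$. By (\ref{eq:S}), the numbers $Q^{(j)}_{\theta'}(\zeta_0)$ with $j\le d$ vary by $O_d(r_w^2)$ as $\theta'$ ranges over the pasts that end with $w$. These pasts therefore confine $\varphi$ to a set of measure $O_{c,d}(r_w^2)$. The SSC gives $\dim_HK<2$, so $\sum_{w\in\I^n}r_w^2\to0$. This proves the claim.

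Choose a compact set of states with $\theta\in\Theta$ that have the property in the claim and have total measure greater than $1-\eps_1$. Two of these states with the same $z$ and different last letters have different analytic curves, and hence different jets of some order. By compactness the order and the difference are uniform, and they remain so on a small neighbourhood $U_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sub}]
Choose a small $\eps_1$, depending only on $|\I|$, $\chi$ and $s$, and take $U_1$, $k_0$, $\rho_1$ from Lemma \ref{lem:decode}. Given $\eps$, let $\eps_2$ be small. Then let $m$ be large, and put $\rho_2=e^{-(\chi-\eps_2)m}$. Let $U_2$ be the open set of states $\omega=(\theta,z,\varphi)$ such that the first $m$ letters of $z$ form a word $u$ with $r_u\le\rho_2/m$, and
\begin{equation}\label{eq:flat}
\mu_0\{|\ell_\omega|\le\rho_2\}<\rho_2^{1-\eps_2}.
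\end{equation}
Averaging over $\varphi$ shows that the $P$-mean of the left-hand side is
\[
\lesssim\rho_2\iint|z-\zeta|^{-1}\,\mathrm d\mu_0(z)\,\mathrm d\mu_0(\zeta)\lesssim\rho_2 .
\]
So $P(U_2)>1-\eps_2$ for large $m$.

Let $M$ be large. Let $V$ consist of the words of length $M$ that are good for both $U_1$ and $U_2$ in the sense of Lemma \ref{lem:erg}, have weight $e^{-(h\pm\eps_2)M}$, and satisfy $r_v=e^{-(\chi\pm\eps_2)M}$. Their total weight is at least $1/2$, so $|V|=e^{(h\pm2\eps_2)M}$. A concatenation $w$ of $n$ of them has $r_w=e^{-(\chi\pm2\eps_2)Mn}$. This gives (a). We take $r_0$ small in terms of all these choices.

To prove (b), let $n$ be the largest integer with $e^{-(\chi+2\eps_2)Mn}r_p\geq C\rho$, where $C$ is large in terms of $\rho_2$. If there is no such $n\geq0$, then (b) is trivial. For each $w\in V^n$ such that $K_{pw}$ meets the tube $\{|\Pi-x|\le\rho\}$, choose a point of the intersection and follow its states along $w$. Cut $w$ from left to right. Take a step of $m$ letters when the current state is in $U_2$ and $m$ letters remain, and otherwise take a step of one letter. There are at most $2\eps_2Mn+m$ short steps.

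Suppose that several of these words share an initial segment and then take a long step. Let $\omega$ be the state of one of them after the common segment. By (\ref{eq:state}) and the choice of $C$ and $r_0$, the cylinders of all their next $m$ letters lie in $\{|\ell_\omega|\le\rho_2\}$. By (\ref{eq:flat}), these cylinders have total weight at most $\rho_2^{1-\eps_2}$. Multiplying over the long steps and summing over the patterns of steps, we find that the words $w$ have total weight $\lesssim e^{-(\chi-\eps_3)Mn}$. Here $\eps_3\to0$ as $\eps_2\to0$ and $m\to\infty$. Each word has weight at least $e^{-(h+\eps_2)Mn}$, so their proportion in $V^n$ is $\lesssim e^{-(\chi-\eps_3-3\eps_2)Mn}$. This gives (b).

To prove (c), we may assume that $\rho$ is small. Fix the number $n$ of blocks of $u$, and note that $Mn\le2\chi^{-1}\log(1/\rho)$. We recover the letters of $u$ from right to left. Suppose that the letters after some position are known, and form the word $u'$. Then we know the point $u'\cdot y$. Pushing the given jet forward by $f_{u'}$, we also know the jet of the level curve at that point, up to $O(\rho^{2k_0}r_{u'}^{-k_0})=O(\rho^{k_0})$. By (\ref{eq:state}), we know the jet of the curve of the state at that position up to $\rho_1/2$. If this state is in $U_1$, the preceding letter is therefore determined.

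The state is outside $U_1$ at no more than $2\eps_1Mn$ positions. Choosing these positions and their letters gives at most $e^{(s-1)\chi Mn/16}$ words, provided $\eps_1$ was small enough. Summing over $n$ gives (c).
\end{proof}

\section{Rectangles in a tube}\label{sec:rect}

Put
\[
\gamma=s-1,\qquad k=4k_0,\qquad\alpha=\frac{\gamma}{8k(2k^2+3)},\qquad\eps=\frac{\gamma\alpha}{4}.
\]
From now on we work with the subsystem that Proposition \ref{prop:sub} gives for this $\eps$, and $K$ denotes its attractor. Let $\nu$ be the image of $\mu$ under $\Pi$, and let $B(x,r)=[x-r,x+r]$. We say that $(x,r)$ is \textit{$C_0$-rich} if
\begin{equation}\label{eq:rich}
\nu(B(x,\rho))\le C_0(\rho/r)^{1+\eps}\,\nu(B(x,r))\qquad\text{for all }\rho\geq r.
\end{equation}
Given such a pair, put $t(z)=(\Pi(z)-x)/r$ and let $\PP$ be $\mu$ conditioned on $\{|t|\le1\}$.

A measurable map $Y$ on $K$ is an \textit{$(A,C_1)$-colouring} if the following holds. Let $y\in K$, and let $\Q$ be a set of words $q$ with $r_q\geq2^{4A}r$ such that all the ratios $G_q(y)/G_{q'}(y)$ are within $2^{-2A}$ of $1$. Then $Y(q\cdot y)$ takes at most $C_1$ values for $q\in\Q$.

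The next proposition is the main tool of the paper.

\begin{prop}\label{prop:rect}
Let $C_0,C_1\geq1$ and $0<c_0<1/2$. There are $c>0$ and $\Lambda>4$ such that the following holds for all sufficiently large $A$ and all $r$ sufficiently small in terms of $A$. Let $(x,r)$ be $C_0$-rich, let $Y$ be an $(A,C_1)$-colouring, and let $E\subseteq\{|t|\le1\}$ satisfy $\PP(E)\geq1/4$. Then there are words $q,q'$ with $r_q,r_{q'}\le2^{\Lambda A/2}r$ and points $y,y'\in K$ such that $q\cdot y$, $q\cdot y'$, $q'\cdot y$, $q'\cdot y'$ all lie in $E$,
\[
Y(q\cdot y)=Y(q'\cdot y),\qquad Y(q\cdot y')=Y(q'\cdot y'),
\]
and
\begin{equation}\label{eq:mixed}
c\le\big|t(q\cdot y')-t(q\cdot y)-t(q'\cdot y')+t(q'\cdot y)\big|\le c_0 .
\end{equation}
\end{prop}

\begin{proof}
Call such a quadruple a \textit{rectangle}, and suppose that there is none. Fix an integer $N$ with $(1+1/k)^N\geq24/\gamma$, and put
\[
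n_l=\Big(1+\frac1k\Big)^l\,\frac{6kA}{\alpha}\quad(0\le l\le N),\qquad
\Lambda=\frac{3n_N}{A},
\]
\[
\eta_1=\frac{\alpha}{32NC_0C_1},\qquad
\eta=\frac{\eta_1^2}{2\cdot3^k(k+1)}.
\]
We choose $H$ large in terms of $\eta$, and then $c$ small in terms of $H$. The notation $o(1)$ refers to $A\to\infty$. In Steps 1--4 we fix $l<N$ and write $n=n_l$ and $\delta=2^{-n}$.

\medskip\noindent\textit{Step 1: cells.} Write a point $z$ with $|t(z)|\le1$ as $z=q\cdot y$, where $q$ is its $(r/\delta)$-prefix. Let $v_j$ be the $2^{-jH}$-prefix of $y$. Put
\[
\mathcal J=\{j:\delta^{1-\alpha}\le2^{-jH}\le\delta^{1/k}\},\qquad j_0=\min\mathcal J .
\]
The number $(\delta/r)\,G_q(v_{j_0}\cdot0)$ has modulus $\approx1$. Round it to a point $e$ of the lattice $2^{-3A}\mathbb Z[i]$. Take orthonormal coordinates $(\xi,\zeta)$ with the $\zeta$-axis in the direction of $e$.

Within distance $O(\delta^{1/k})$ of $K_{v_{j_0}}$ we have $G_q=(r/\delta)\,e\,(1+O(2^{-3A}))$. In this region the curve $\{\Pi\circ f_q=x\}$ is the graph of a function of $\xi$ whose derivatives up to order $k+1$ are bounded. Let $P_q$ be $|e|/\delta$ times its Taylor polynomial of degree $k$ at $\xi(v_{j_0}\cdot0)$. The Taylor remainder is $O(\delta^{1+1/k})$. So on $K_{v_{j_0}}$ we have
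\begin{equation}\label{eq:model}
t(q\cdot y)=|e|\,\zeta(y)/\delta-P_q(\xi(y))+o(1)
\end{equation}
whenever one of the two sides has modulus at most $3$.

For $j\in\mathcal J$ write
\[
P_q\big(\xi(v_j\cdot0)+2^{-jH}\xi\big)=b_0+b_1\xi+\dots+b_k\xi^k .
\]
The \textit{cell} of $z$ at level $j$ consists of $v_j$, $e$, and the cube containing $(b_0,\dots,b_k)$ in a fixed grid. We take this grid so fine that two polynomials from one cube differ by at most $c_0/4$ on $K_{v_j}$. Implicit constants may now also depend on $c_0$. The \textit{subcell} of $z$ is the cube containing $(b_1,\dots,b_k)$ in the grid of mesh $2^{-kH}$.

Given a cell, let $\Q$ be the set of words $q$ that occur in it, with the weights $\mu(K_q)$. Let $Z$ be the set of $y\in K_{v_j}$ such that $|t(q\cdot y)|\le1$ for some $q\in\Q$. By (\ref{eq:model}), $|t|\le2$ on $\Q\cdot Z$. The sets $\Q\cdot Z$ belonging to different cells of level $j$ are disjoint, so (\ref{eq:rich}) gives
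\begin{equation}\label{eq:total}
\sum_{\text{cells}}\mu(\Q\cdot Z)\le\nu(B(x,2r))\le4C_0\,\nu(B(x,r)).
\end{equation}
On $\Q\cdot Z$ the measure $\mu$ is a product measure.

Call a subcell \textit{heavy} if it carries more than the fraction $\eta$ of the weight of $\Q$. Call a word $v_{j+1}$ \textit{heavy} if $\mu(Z\cap K_{v_{j+1}})>\eta\mu(Z)$. A cell has at most $1/\eta$ heavy subcells and at most $1/\eta$ heavy words. We call $z$ \textit{light at level $j$} if neither its subcell nor its word $v_{j+1}$ is heavy.

\medskip\noindent\textit{Step 2: light points are rare in $E$.} We show that in every cell the light points of $E$ occupy less than the fraction $C_1\eta_1$ of $\Q\cdot Z$. The argument is that of K\H ov\'ari, S\'os and Tur\'an \cite{KST}.

Suppose that this fails in some cell. For each $y\in Z$, the map $q\mapsto Y(q\cdot y)$ takes at most $C_1$ values on $\Q$. Number them in order of first occurrence. For one of these numbers, the light points of $E$ that carry it occupy at least the fraction $\eta_1$ of $\Q\cdot Z$. Let $Z_q\subseteq Z$ be the section of this set over $q$.

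By the Cauchy--Schwarz inequality, the weighted mean of $\mu(Z_q\cap Z_{q'})/\mu(Z)$ over $q,q'\in\Q$ is at least $\eta_1^2$. Pairs in equal or adjacent subcells contribute at most $3^k\eta\le\eta_1^2/2$, because only subcells that are not heavy contribute. So there are $q,q'$ in non-adjacent subcells with $\mu(Z_q\cap Z_{q'})\geq\eta_1^2\mu(Z)/2$.

The set $Z_q\cap Z_{q'}$ avoids the heavy words, so it meets at least $k+1$ different cylinders $K_{v_{j+1}}$. Choose a point in each of $k+1$ of them. These points are $\gtrsim2^{-(j+1)H}\gg\delta$ apart, and they lie within $O(\delta)$ of a graph of bounded slope. Hence their $\xi$-coordinates are also $\gtrsim2^{-(j+1)H}$ apart.

In the rescaled variable, $P_q-P_{q'}$ has a non-constant coefficient of size at least $2^{-kH}$. By Lagrange interpolation, its values at two of the chosen points, say $y$ and $y'$, differ by at least $2c$, where $c>0$ depends on $H$ but not on $A$. They differ by at most $c_0/2$. Now (\ref{eq:model}) gives (\ref{eq:mixed}), and we have found a rectangle. This is a contradiction.

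By (\ref{eq:total}), the light points of $E$ at each level have $\PP$-measure at most $4C_0C_1\eta_1$. Since $|\mathcal J|\le n/H$, Markov's inequality gives
\begin{equation}\label{eq:light}
\PP\{z\in E:z\text{ is light at more than }\alpha n/H\text{ levels}\}\le\frac1{8N}.
\end{equation}

\medskip\noindent\textit{Step 3: heavy words are rare.} Fix $q$ and $v_j$, where $0\le j\le n/H-1$. By Proposition \ref{prop:sub}(b), the words $v_{j+1}$ for which $K_{qv_{j+1}}$ meets $\{|t|\le1\}$ have relative measure $\lesssim2^{-(1-\eps)H}$ in $K_{v_j}$. If $j\in\mathcal J$, the heavy words are determined by $q$ and $v_j$. By Proposition \ref{prop:sub}(a), they have relative measure $\lesssim\eta^{-1}2^{-(1-\eps)H}2^{-\gamma H}$.

The cylinders $K_q$ that meet $\{|t|\le1\}$ have total measure
\begin{equation}\label{eq:prefix}
\le\nu(B(x,O(r/\delta)))\lesssim C_0\,\delta^{-1-\eps}\,\nu(B(x,r)).
\end{equation}
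Multiply over $j$, and sum over $q$ and over the possible sets of heavy levels. We get
\begin{equation}\label{eq:heavy}
\PP\{v_{j+1}\text{ is heavy for more than }\alpha n/H\text{ levels}\}
\lesssim_{H,C_0}\big(O(1)/\eta\big)^{n/H}2^{(2\eps-\gamma\alpha)n}.
\end{equation}
Since $2\eps=\gamma\alpha/2$, this is $o(1)$ if $H$ is large.

\medskip\noindent\textit{Step 4: heavy subcells leave few choices for the past.} Let $E_l$ be the set of points of $E$ that lie in neither of the sets in (\ref{eq:light}) and (\ref{eq:heavy}). The subcell of such a point is heavy at all but $2\alpha n/H$ of the levels in $\mathcal J$. Let $w_l$ be the $\delta$-prefix of $y$, and define $w_N$ in the same way from $n_N$. Fix $w_l$, which determines all the $v_j$ with $j\in\mathcal J$. We count the possible cells of the points of $E_l$, starting at $j=\max\mathcal J$ and ending at $j_0$.

There are $\lesssim2^{6A}\le\delta^{-\alpha}$ values of $e$. At the first level we have $b_1=O_H(\delta^{-\alpha})$ and $b_i=O_H(1)$ for $i\geq2$. At every level, (\ref{eq:model}) shows that $b_0$ is determined up to $O(1)$ by $e$, $w_l$ and the other coefficients. So there are $O_H(\delta^{-2\alpha})$ cells at the first level.

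A cell has $O(2^{k^2H})$ subcells, of which at most $1/\eta$ are heavy. The non-constant coefficients at level $j-1$ are linear functions, of norm $O(2^{kH})$, of those at level $j$. So the subcell at level $j$ leaves $O(1)$ choices for the cell at level $j-1$. If $H$ and $A$ are large, the number of possible cells at level $j_0$ is therefore at most
\[
O_H(\delta^{-2\alpha})\,\big(O(1)/\eta\big)^{n/H}\,2^{2k^2\alpha n}\le\delta^{-(2k^2+3)\alpha}=\delta^{-\gamma/(8k)}.
\]

Fix a point $y_0\in K_{w_l}$. The cell at level $j_0$ determines our graph up to $O(\delta)$ over an interval of length $\gtrsim_H\delta^{1/k}$. Hence it determines the $k_0$-jet at $y_0$ of the level curve of $\Pi\circ f_q$ through $y_0$, up to $O_H(\delta^{1-k_0/k})=O_H(\delta^{3/4})$.

Let $u$ be the part of $q$ that follows the $2^{n_{l+1}}r$-prefix of $z$. Then $r_u\approx\delta^{1/k}$. Apply Proposition \ref{prop:sub}(c) with $\rho\approx\delta^{1/k}$, so that $\rho^{2k_0}\approx\delta^{1/2}$. Each cell allows $\lesssim\delta^{-\gamma/(8k)}$ words $u$. The word $w_{l+1}$ agrees with $uw_l$ except for $O(1)$ final letters. We conclude that, for points of $E_l$, the word $w_l$ leaves $\lesssim2^{\gamma n_l/(4k)}$ choices for $w_{l+1}$.

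\medskip\noindent\textit{Step 5: conclusion.} By Proposition \ref{prop:sub}(a), there are $\lesssim2^{3n_0}\le2^{\gamma n_N/8}$ words $w_0$. Also $\sum_{l<N}n_l\le kn_N$. So on $\bigcap_{l<N}E_l$ the word $w_N$ takes $\lesssim_N2^{3\gamma n_N/8}$ values. By Proposition \ref{prop:sub}(a) and the estimate (\ref{eq:prefix}) for $n=n_N$, each value has probability $\lesssim C_02^{-(\gamma-2\eps)n_N}$. Hence $\PP(\bigcap_{l<N}E_l)=o(1)$. Together with (\ref{eq:light}) and (\ref{eq:heavy}) this gives $\PP(E)\le1/8+o(1)$, a contradiction.
\end{proof}

\section{Intervals in the images of self-conformal sets}\label{sec:main}

In this section we use rectangles to show that $\nu$ is evenly spread near every rich pair, and we deduce Theorem \ref{thm:main}. For probability measures on $[-R,R]$ put
\[
d(\lambda,\lambda')^2=\sum_{j\geq1}2^{-j}\Big|\int g_j\,\mathrm d\lambda-\int g_j\,\mathrm d\lambda'\Big|^2,
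\]
where $(g_j)$ is dense in the unit ball of $C[-R,R]$. This metric induces the weak topology.

\begin{lem}\label{lem:inv}
Let $R\geq20$, $2^{9-R}\le\beta<1$, $0<\tau<1$ and $0<c\le\tau/4$. There is $\eta>0$ with the following property. For $j=1,2$ let $m_j$ be a finite atomic measure on $\R$. Let $m_j'$ be obtained from $m_j$ by moving each atom by an amount within $\eta$ of $h_j\in[-2,2]$, where $c\le|h_1-h_2|\le\tau/4$. Let $\lambda_j,\lambda_j'$ be the normalised restrictions of $m_j,m_j'$ to $[-R,R]$. Suppose that all four give mass at least $\beta$ to $[-1,1]$, and that $d(\lambda_1,\lambda_2)\le\eta$ and $d(\lambda_1',\lambda_2')\le\eta$. Then
\begin{equation}\label{eq:even}
\lambda_1((-\tau,\tau))\geq\frac\tau{25}\,\lambda_1([-1,1]).
\end{equation}
\end{lem}

\begin{proof}
Suppose not, and take a convergent sequence of counterexamples with $\eta\to0$. Then $\lambda_1,\lambda_2\to\lambda$ and $\lambda_1',\lambda_2'\to\lambda'$, where
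\[
\lambda([-1,1])\geq\beta,\qquad\lambda((-\tau,\tau))\le\frac\tau{25}\,\lambda([-1,1]).
\]
The ratios $m_j([-R,R])/m_j'([-R,R])$ lie in $[\beta,1/\beta]$. So on $(3-R,R-3)$ the measure $\lambda'$ is a positive multiple of the translate of $\lambda$ by $h_1$, and also of its translate by $h_2$. With $\Delta=|h_1-h_2|$, it follows that for some $\kappa>0$ we have $\lambda(B+\Delta)=\kappa\lambda(B)$ for all Borel sets $B\subseteq(5-R,R-5)$.

Translating $[-1,1]$ by $\pm\lfloor(R-8)/\Delta\rfloor\Delta$, we get
\[
\max\{\kappa,1/\kappa\}^{1/\Delta}\le\beta^{-1/(R-9)}\le2 .
\]
At most $3/\Delta$ of the intervals $[j\Delta,(j+1)\Delta)$ meet $[-1,1]$, so their masses differ by a factor of at most $8$. At least $\tau/\Delta$ of them lie in $(-\tau,\tau)$. Hence $\lambda((-\tau,\tau))\geq\tau\lambda([-1,1])/24$, a contradiction.
\end{proof}

\begin{prop}\label{prop:even}
Let $C_0\geq1$ and $0<\tau<1$. If $r$ is sufficiently small and $(x,r)$ is $C_0$-rich, then
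\[
\nu(B(x,\tau r))\geq\frac\tau{50}\,\nu(B(x,r)).
\]
\end{prop}

\begin{proof}
Choose $R\geq20$ so large that $\beta=1/(8C_0R^2)$ is at least $2^{9-R}$. Let $\PP_R$ be $\mu$ conditioned on $\{|t|\le R\}$. By (\ref{eq:rich}), $\PP_R\{|t|\le1\}\geq8\beta$.

Take $c$ and $\Lambda$ from Proposition \ref{prop:rect}, with $c_0=\tau/4$ and with the constant $C_1$ found below, which depends only on the system and $\Pi$. Take $\eta$ from Lemma \ref{lem:inv}, and an integer $I\geq4/(\eta^2\beta)$. For a large $A$ put
\[
A_i=\Lambda^{I+1-i}A,\qquad\sigma_i=2^{3A_i}r,\qquad\rho_i=2^{-2A_i}\qquad(1\le i\le I+1).
\]

We define maps $Y_i(z)=(y_i,X_i)$ that remember less and less of $z$. Here $z=p_i\cdot y_i$ for a prefix $p_i$, and $X_i$ approximates $G_{p_i}(y_i)$. We write $u_i$ for the $\rho_i$-prefix of $y_i$. By \textit{rounding at stage $i$} we mean rounding the logarithm of a complex number to a fixed grid of mesh $\approx\rho_i$ in $\C/2\pi i\mathbb Z$.

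Let $p_1$ be the $\sigma_1$-prefix of $z$, and let $X_1$ be the rounding of $G_{p_1}(u_1\cdot0)$. Given $Y_i$, let $v$ be the $(\sigma_{i+1}/|X_i|)$-prefix of $y_i$, and write $y_i=v\cdot y_{i+1}$ and $p_{i+1}=p_iv$. Let $X_{i+1}$ be the rounding at stage $i+1$ of $X_i\,\overline{f_v'(u_{i+1}\cdot0)}$.

By construction $Y_{i+1}$ is a function of $Y_i$. Since $\sigma_{i+1}\ll\sigma_i\rho_i$, the word $v$ extends $u_i$. Induction then shows that:
\begin{enumerate}
\item[(i)] whether a word is the prefix $p_i$ of $z$ depends only on that word, and $X_i$ depends only on $p_i$ and $u_i$;
\item[(ii)] $r_{p_i}\approx|X_i|\approx\sigma_i$, and $G_{p_i}=X_i(1+O(\rho_i))$ within distance $O(\rho_i)$ of $K_{u_i}$.
\end{enumerate}

Each $Y_i$ is an $(A_i,C_1)$-colouring for a fixed $C_1$. Indeed, let $y$ and $\Q$ be as in the definition. The prefix $p_i$ of $q\cdot y$ has the form $qv$, where $v$ is a prefix of $y$ with $|G_q(y)|r_v\approx\sigma_i$. This leaves $O(1)$ choices for $v$. For each of them, (ii) leaves $O(1)$ choices for $X_i$.

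Let $\lambda_i(z)$ be the conditional law of $t$ given $Y_i$ under $\PP_R$. Since $\mu$ is a Bernoulli measure, (i) shows that $\lambda_i(z)$ is the normalised restriction to $[-R,R]$ of
\[
m(z)=\sum_p\mu(K_p)\,\delta_{t(p\cdot y_i)} .
\]
The sum is over the stage $i$ prefixes $p$ that, when followed by $u_i$, give the value $X_i$.

Suppose that $z$ and $z'$ have the same $p_i$ and $u_i$. Then the sums for $m(z)$ and $m(z')$ run over the same words $p$. By (ii), for each of these words
\[
t(p\cdot y_i')-t(p\cdot y_i)=r^{-1}\operatorname{Re}\big(\overline{X_i}(y_i'-y_i)\big)+O(\sigma_i\rho_i^2/r),
\]
and the error term is $O(2^{-A_i})$. So, for large $A$,
\begin{equation}\label{eq:shift}
m(z')\text{ arises from }m(z)\text{ by moving each atom by }t(z')-t(z)\text{, up to an error }\eta.
\end{equation}

The sequence $(\lambda_i)$ is a reverse martingale. By orthogonality of its increments, there is $i\le I$ with $\int d(\lambda_i,\lambda_{i+1})^2\,\mathrm d\PP_R\le1/I$. For this $i$,
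\[
\PP\{d(\lambda_i,\lambda_{i+1})>\eta/2\}\le\frac{4}{8\beta I\eta^2}\le\frac18,\qquad
\PP\{\lambda_i([-1,1])<\beta\}\le\frac{\beta}{8\beta}=\frac18 .
\]
Let $E$ be the set of $z$ with $|t(z)|\le1$ that lie in neither of these two sets and for which $\lambda_i(z)$ fails (\ref{eq:even}).

Suppose that $\PP(E)\geq1/4$. Proposition \ref{prop:rect}, applied with $A_{i+1}$ and $Y_{i+1}$, gives a rectangle $q,q',y,y'$ with $r_q,r_{q'}\le2^{A_i/2}r$. Since $r_{p_iu_i}\approx2^{A_i}r$, the points $q\cdot y$ and $q\cdot y'$ have the same $p_i$ and $u_i$. So do $q'\cdot y$ and $q'\cdot y'$. Hence (\ref{eq:shift}) applies to both pairs.

The equalities of colours give $\lambda_{i+1}(q\cdot y)=\lambda_{i+1}(q'\cdot y)$, and so $d(\lambda_i(q\cdot y),\lambda_i(q'\cdot y))\le\eta$. The same holds at $y'$. By (\ref{eq:mixed}), the measures
\[
m_1=m(q\cdot y),\quad m_2=m(q'\cdot y),\quad m_1'=m(q\cdot y'),\quad m_2'=m(q'\cdot y')
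\]
satisfy the hypotheses of Lemma \ref{lem:inv}. So $\lambda_i(q\cdot y)$ satisfies (\ref{eq:even}), contrary to $q\cdot y\in E$.

Thus $\PP(E)<1/4$. The $Y_i$-measurable set $W$ on which $\lambda_i$ satisfies (\ref{eq:even}) therefore has $\PP(W)\geq1/2$. Hence
\[
\PP_R\{|t|<\tau\}\geq\frac\tau{25}\int_W\lambda_i([-1,1])\,\mathrm d\PP_R
=\frac\tau{25}\,\PP_R(W\cap\{|t|\le1\})\geq\frac\tau{50}\,\PP_R\{|t|\le1\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\tau$ with $\tau^\eps\le1/50$, and put $C_0=\tau^{-1-\eps}\geq50$. If $r$ is small and $(x,r)$ is $C_0$-rich, then Proposition \ref{prop:even} gives $\nu(B(x,r))\le\tau^{-1-\eps}\nu(B(x,\tau r))$. Considering $\rho\geq r$ and $\tau r\le\rho\le r$ separately, we see that $(x,\tau r)$ is $C_0$-rich. By induction $\nu(B(x,\tau^jr))>0$ for all $j$, so $x\in\Pi(K)$.

It remains to find an interval of such $x$. For $\nu$-almost every $x_0$ we have $\nu(B(x_0,\rho))\rho^{-1-\eps}\to\infty$ as $\rho\to0$. Fix such a point. There are arbitrarily small $r$ for which $(x_0,r)$ is $2$-rich. If $|x-x_0|\le r$ and $\rho\geq2r$, then
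\[
\nu(B(x,\rho))\le\nu(B(x_0,2\rho))\le2(2\rho/r)^{1+\eps}\nu(B(x_0,r))\le32\Big(\frac\rho{2r}\Big)^{1+\eps}\nu(B(x,2r)).
\]
So $(x,2r)$ is $C_0$-rich, and $B(x_0,r)\subseteq\Pi(K)$. The last assertion of the theorem follows by restricting a projection to small neighbourhoods of the points of the original attractor.
\end{proof}

\section{Julia sets}\label{sec:julia}

We check Schwarzian separation for systems of inverse branches, using the following theorem of Levin \cite[Theorem 1]{Lev}.

\begin{thm}\label{thm:levin}
Let $F$ be a rational map whose Julia set $J$ is neither the whole sphere nor contained in a circle, and let $B$ be a disc that meets $J$. Call a meromorphic function $\sigma$ on $B$ a symmetry if $\sigma^{-1}(J)=J\cap B$. Then every normal family of symmetries with no constant limit function is finite.
\end{thm}

\begin{lem}\label{lem:finite}
Let $F$ be as in Theorem \ref{thm:levin}. Every conformal IFS with the SSC that consists of branches of inverse iterates of $F$ is Schwarzian separated.
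\end{lem}

\begin{proof}
For a word $w$ let $n_w$ be the integer with $F^{n_w}\circ f_w=\mathrm{id}$. If $\theta=\vartheta w$, then $\Phi_\theta=L\circ\Phi_\vartheta\circ f_w$, where $L$ is affine, $|L'|\approx1/r_w$ and $L^{-1}(0)=\Phi_\vartheta(f_w(0))$. So $\Psi_\theta=\Phi_\theta^{-1}$ satisfies
\[
\Psi_\theta=F^{n_w}\circ\Psi_\vartheta\circ L^{-1}.
\]
The right-hand side is defined on a disc of radius $\gtrsim1/r_w$ about $0$. Hence $\Psi_\theta$ extends to a non-constant meromorphic function on $\C$ that depends continuously on $\theta$. It is not rational, because it factors through arbitrarily high iterates of $F$.

If $S_{\theta'}=S_\theta$, then $\Phi_{\theta'}=L\circ\Phi_\theta$ for a M\"obius map $L$, and so $\Psi_{\theta'}=\Psi_\theta\circ L^{-1}$. If $L$ were not affine, then $\Psi_{\theta'}$ would be meromorphic at $\infty$, and hence rational. So $L$ is affine, and the normalisation at $0$ gives $\Phi_{\theta'}=\Phi_\theta$.

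Now let $\theta_1,\dots,\theta_N$ be distinct pasts with the same limit geometry. For a small $\rho$ write $\theta_i=\vartheta_iw_i$ with $r_{w_i}\approx\rho$, where the words $w_i$ are distinct. Then
\[
\Phi_{\vartheta_i}\circ f_{w_i}=L_i\circ\Phi_{\vartheta_1}\circ f_{w_1}
\]
for affine maps $L_i$ with $|L_i'|\approx1$ and $|L_i(0)|\lesssim1$. The functions $\sigma_i=\Psi_{\vartheta_i}\circ L_i\circ\Phi_{\vartheta_1}$ therefore belong to a compact family of non-constant meromorphic functions on $D$ that depends only on the IFS.

We have $\sigma_i\circ f_{w_1}=f_{w_i}$, so the $\sigma_i$ are distinct by the SSC. By analytic continuation $F^{n_{w_i}}\circ\sigma_i=F^{n_{w_1}}$ on $D$. As $J$ is completely invariant, each $\sigma_i$ is a symmetry. By Theorem \ref{thm:levin}, the compact family contains only finitely many symmetries. Hence $N$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:julia}]
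There is nothing to prove if $J$ is the whole sphere. Otherwise Theorem \ref{thm:levin} applies, since $\dim_HJ>1$. In a suitable M\"obius coordinate, $J$ contains the attractor $K$ of a conformal IFS of inverse branches with the SSC and $\dim_HK>1$. This system is Schwarzian separated by Lemma \ref{lem:finite}. In the new coordinate, an orthogonal projection or a distance function is smooth and has non-zero gradient away from at most two points. So Theorem \ref{thm:main} applies.
\end{proof}

\section{Examples}

\begin{example}\label{ex:cubic}
An arbitrarily small cubic term can create intervals in every direction. For $j\in\{m+in:m,n\in\{-1,0,1\}\}$ and a small $\tau\geq0$ let
\[
f_j(z)=\frac j2+\frac{z+\tau jz^3}{5}.
\]
This is a conformal IFS with the SSC, and its attractor has dimension close to $\log9/\log5>1$. For $\tau=0$, the projection onto the real axis is a Cantor set of length zero.

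For small $\tau>0$ we have $\mathcal Sf_j=6\tau j+O(\tau^2)$. So (\ref{eq:S}) gives $|S_\theta|\le9\tau$ and $|S_{\theta j}-6\tau j|<\tau$ on $D$. Thus $S_\theta$ determines the last letter of $\theta$, and by (\ref{eq:S}) and induction it determines $\theta$. By Theorem \ref{thm:main}, every projection of the attractor contains an interval. The same estimates hold for all sufficiently small holomorphic perturbations of this system.
\end{example}

\begin{example}
Let $c$ lie outside the Mandelbrot set. Then $z^2+c$ is hyperbolic and its Julia set $J_c$ is a Cantor set. If $\dim_HJ_c<1$, then every projection of $J_c$ has length zero. If $\dim_HJ_c>1$, then every projection and every pinned distance set of $J_c$ contains an interval, by Theorem \ref{thm:julia}. By Shishikura's theorem \cite{Shi}, the second case occurs arbitrarily close to every boundary point of the Mandelbrot set.
\end{example}

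\end{document}
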